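\documentclass[draft,onecolumn,10pt]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{\textit{Theorem}}
\newtheorem{lemma}{\textit{Lemma}}
\newtheorem{corollary}{\textit{Corollary}}
\newtheorem{definition}{\textit{Definition}}
\newtheorem{remark}{\textit{Remark}}
\newtheorem{example}{\textit{Example}}
\newtheorem{construction}{\textit{Construction}}

\begin{document}

\title{Complete Circular Florentine Rectangles Exist Only for Prime Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Circular Florentine rectangles (CFRs) determine the sizes of several families of spectrally constrained sequences (SCSs) and perfect sequences with optimal cross-correlation. A CFR on $N$ symbols has at most $N-1$ rows, and this number is attained when $N$ is prime. We settle the long-standing question of whether it can be attained for a composite $N$: it cannot. Equivalently, a generalized Hadamard matrix of order $N$ over $\mathbb{Z}_N$, or a projective plane of order $N$ with an elation of order $N$, exists if and only if $N$ is prime. It follows that for composite $N$ a CFR has fewer than $N-1-\frac12(3N)^{1/3}$ rows. We also show that CFRs are necessary for optimal interleaved SCS sets, so the same limits hold for these sets.
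\end{abstract}

\section{Introduction}

\subsection{Background}
A system operating over non-contiguous spectrum needs sequences that place no power on a set $\Omega$ of forbidden carriers and interfere little with one another \cite{liu}. Ye, Zhou, Liu, Tang and Fan \cite{ye} showed that two such spectrally constrained sequences (SCSs) of length and energy $L$, with uniform power on the admissible carriers, have maximum periodic cross-correlation at least $L/\sqrt{L-|\Omega|}$. They also built unimodular families attaining this bound, with one sequence for each row of a circular Florentine rectangle (CFR). CFRs play the same role for perfect sequences with optimal cross-correlation \cite{songsong,zhang}. The number of users in all these designs is governed by $\tilde F(N)$, the largest number of rows of a CFR on $N$ symbols.

One always has $\tilde F(N)\le N-1$, and we call a CFR with $N-1$ rows \emph{complete}. For prime $N$, the multiplication table of $\mathbb{Z}_N$ gives a complete CFR. Whether there are other orders is a question going back to the study of Tuscan squares by Golomb, Taylor, Etzion and Song \cite{gt,get,song}. It is equivalent to asking which cyclic groups have a complete set of orthomorphisms \cite{evans}. It is also the cyclic case of the problem of determining the groups $G$ that admit a generalized Hadamard matrix of order $|G|$. That problem is part of the prime power conjecture for projective planes (see \cite{efo}).

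Even orders are excluded by a simple sum argument. To the best of our knowledge, the general nonexistence results for odd $N$ all come from norm equations or from rational quadratic and Hermitian forms. They include the Bruck--Ryser theorem \cite{br}, the criteria of de Launey \cite{delauney}, Brock \cite{brock} and Winterhof \cite{winterhof}, and the case $N\equiv15\pmod{18}$ in \cite{song}. Such tests cannot exclude a square or a prime power, and they also miss squarefree orders such as $39$ and $55$. Accordingly, \cite[Table I]{ye} lists $N-1$ as a possible value of $\tilde F(N)$ for $N=25,27,39,49,55,63$.

More is known when a second group acts regularly on the rows and columns, as it does for planar functions. Ma \cite{ma} obtained strong restrictions on planar functions over cyclic groups. Blokhuis, Jungnickel and Schmidt \cite{bjs} proved the prime power conjecture for planes of order $N$ with an abelian collineation group of order $N^2$. These arguments work with a single element of a commutative group ring, and an arbitrary CFR supplies no such element.

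\subsection{Motivations and Contributions}
We answer the question for every $N$, with no symmetry assumption (see \textit{Theorem \ref{thmain}}):
\[
\tilde F(N)=N-1\quad\text{if and only if}\quad N\text{ is prime}.
\]
A complete CFR gives a square matrix whose entries are powers of an indeterminate $X$. The classical tests evaluate this matrix at one root of unity at a time. We instead compare different specializations of $X$, in two ways.

If $N$ has a square factor, we compute the middle invariant of the Smith normal form both in characteristic $p$ and in a cyclotomic field. The two values are incompatible (see \textit{Theorem \ref{thsquare}}). If $N$ is squarefree, we form an alternating product of the determinants at roots of unity of all orders dividing $N$. This product must be a root of unity, and its residues then conflict with the Galois action on quadratic Gauss sums (see \textit{Theorem \ref{thsquarefree}}). Both arguments apply to a wider class of generalized Hadamard matrices.

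Combining the main theorem with completion theorems for nets, we show that $N-1-\tilde F(N)$ grows at least like $N^{1/3}$ over composite $N$ (see \textit{Theorem \ref{thgap}}). We then prove a converse to the constructions of \cite{ye}: the largest optimal SCS set of their interleaved form has exactly $\tilde F(N)$ members (see \textit{Theorem \ref{thscs}}).

Some of the ingredients have precedents. The symmetry of Smith invariants in \textit{Lemma \ref{lemmiddle}} is classical for designs \cite{lander}, and the use of determinants follows \cite{delauney}. To our knowledge, an alternating product of character values, forced to be a root of unity by local comparisons, also underlies the recent proof of the circulant Hadamard conjecture \cite{openai}. We claim no priority for that idea, and we use no result of \cite{openai}.

\subsection{Organization}
Section II relates CFRs to generalized Hadamard matrices and recalls some facts on cyclotomic fields. Section III treats orders with a square factor, and Section IV treats squarefree orders. Section V derives the main theorem and the new upper bounds. Section VI applies them to SCS sets, and Section VII concludes the paper.

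\section{Preliminaries}
We use the following notation.
\begin{itemize}
\item $\omega_m=e^{2\pi\sqrt{-1}/m}$, and $\bar x$ is the complex conjugate of $x$.
\item $\varphi$ and $\mu$ are the Euler and M\"obius functions.
\item $I$ and $J$ are the identity and all-one matrices, and $A^T$ is the transpose of $A$.
\item $S_m(X)=1+X+\cdots+X^{m-1}$.
\item For a prime ideal $\mathfrak P$ of a number field, a $\mathfrak P$-unit is an element of valuation zero at $\mathfrak P$. Congruences modulo $\mathfrak P$ are taken in the local ring at $\mathfrak P$.
\end{itemize}

\subsection{Circular Florentine Rectangles and Generalized Hadamard Matrices}

\begin{definition}
Let $N\ge2$. An $r\times N$ CFR is an array whose rows $\pi_1,\dots,\pi_r$ are permutations of $\mathbb{Z}_N$ with the following property. For all distinct symbols $a,b$ and all nonzero $k\in\mathbb{Z}_N$, at most one row has $b$ exactly $k$ steps circularly to the right of $a$.
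\end{definition}

\begin{definition}
A $k\times m\lambda$ matrix over $\mathbb{Z}_m$ is a \emph{difference matrix} of index $\lambda$ if the difference of any two of its rows contains every element of $\mathbb{Z}_m$ exactly $\lambda$ times. If $k=m\lambda$, it is a \emph{generalized Hadamard matrix}, written $\mathrm{GH}(\mathbb{Z}_m,\lambda)$.
\end{definition}

The following equivalence is well known (see \cite{song,ye}).

\begin{lemma}\label{lemequiv}
The following are equivalent.
\begin{enumerate}
\item An $r\times N$ CFR exists.
\item There are permutations $g_1,\dots,g_r$ of $\mathbb{Z}_N$ such that $g_i-g_j$ is a permutation whenever $i\ne j$.
\item A difference matrix of index $1$ with $r+1$ rows exists over $\mathbb{Z}_N$.
\end{enumerate}
Moreover, $\tilde F(N)\le N-1$, and $\tilde F(N)=1$ for even $N$.
\end{lemma}

\begin{IEEEproof}
Put $g_i=\pi_i^{-1}$. In row $i$, the symbol $b$ is $g_i(b)-g_i(a)$ steps to the right of $a$. The CFR condition therefore says that $g_i(b)-g_i(a)\ne g_j(b)-g_j(a)$ for $a\ne b$ and $i\ne j$. This is the injectivity of $g_i-g_j$. To pass from 2) to 3), adjoin a zero row. To return, subtract one row from all the others.

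The $r$ elements $g_i(1)-g_i(0)$ are distinct and nonzero, so $r\le N-1$. For even $N$, the values of a permutation sum to $N/2$, whereas those of $g_1-g_2$ sum to $0$. Hence $r\le1$.
\end{IEEEproof}

In particular, a complete CFR exists if and only if a $\mathrm{GH}(\mathbb{Z}_N,1)$ does.

Given a $\mathrm{GH}(\mathbb{Z}_m,\lambda)$ of order $n=m\lambda$, choose integers $d_{i,j}$ representing its entries and set
\[
A(X)=\left[X^{d_{i,j}}\right]_{n\times n}.
\]
For every divisor $q$ of $m$, the definition gives the following congruence over $\mathbb{Z}[X,X^{-1}]$:
\begin{equation}\label{eqgram}
A(X)A(X^{-1})^T\equiv nI+\frac nq\,S_q(X)(J-I)\pmod{X^q-1}.
\end{equation}
Consequently, if $z$ is an element of a commutative ring with $z^m=1$ and $z-1$ is a unit, then $S_m(z)=0$ and
\begin{equation}\label{eqorth}
A(z)A(z^{-1})^T=nI.
\end{equation}

\subsection{Cyclotomic Fields}
We need four standard facts \cite{washington}.
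\begin{enumerate}
\item[F1:] Let $q=p^e$ with $p$ prime. The only prime of $\mathbb{Z}[\omega_q]$ above $p$ is $(\omega_q-1)$. Its residue field is $\mathbb{F}_p$, and $(p)=(\omega_q-1)^{\varphi(q)}$. The $q$-th cyclotomic polynomial is congruent to $(X-1)^{\varphi(q)}$ modulo $p$.
\item[F2:] If $p\nmid d$, then $p$ is unramified in $\mathbb{Q}(\omega_d)$, and the $d$-th roots of unity remain distinct modulo each prime above $p$. We call $p$ \emph{self-conjugate} modulo $d$ if some power of $p$ is congruent to $-1$ modulo $d$. In that case complex conjugation fixes each prime above $p$.
\item[F3:] (Kronecker) If $m$ is odd and $\beta\in\mathbb{Z}[\omega_m]$ satisfies $\beta\bar\beta=1$, then $\beta=\pm\omega_m^j$ for some $j$.
\item[F4:] For an odd prime $p$, the Gauss sum $\gamma_p=\sum_{x=0}^{p-1}\omega_p^{x^2}$ satisfies $\gamma_p\bar\gamma_p=p$. If $a$ is a quadratic nonresidue modulo $p$, the automorphism $\omega_p\mapsto\omega_p^a$ sends $\gamma_p$ to $-\gamma_p$.
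\end{enumerate}

\section{Nonexistence at Orders with a Square Factor}
Let $R$ be a discrete valuation ring with uniformizer $t$. A nonsingular $n\times n$ matrix over $R$ has a Smith normal form
\[
A=V\,\mathrm{diag}(t^{a_1},\dots,t^{a_n})\,W,\qquad 0\le a_1\le\cdots\le a_n,
\]
with $V,W$ invertible over $R$. The \emph{exponents} $a_i$ are unique. For $c\ge1$, the cokernel of $A$ modulo $t^c$ is $\bigoplus_i R/t^{\min(a_i,c)}R$. Hence the numbers $\min(a_i,c)$ depend only on the image of $A$ over $R/t^cR$.

\begin{lemma}\label{lemmiddle}
Let $A^*$ be obtained from $A$ by transposing and applying an automorphism of $R$ to all entries. Suppose that $AA^*=t^hU$ with $U$ invertible over $R$. Then $a_i+a_{n+1-i}=h$ for all $i$. In particular, if $n$ is odd, the middle exponent $a_{(n+1)/2}$ equals $h/2$.
\end{lemma}

\begin{IEEEproof}
An automorphism of $R$ preserves the valuation, so $A^*$ has the same exponents as $A$. On the other hand,
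\[
A^*=t^hA^{-1}U=W^{-1}\mathrm{diag}(t^{h-a_1},\dots,t^{h-a_n})V^{-1}U.
\]
Thus the exponents of $A^*$ are $h-a_n\le\cdots\le h-a_1$. Comparing the two lists proves the lemma.
\end{IEEEproof}

\begin{theorem}\label{thsquare}
Let $m$ and $\lambda$ be odd and coprime. If a $\mathrm{GH}(\mathbb{Z}_m,\lambda)$ exists, then $m$ is squarefree.
\end{theorem}

\begin{IEEEproof}
Let $p$ be a prime factor of $m$, and let $q=p^e$ be the largest power of $p$ dividing $m$. The order $n=m\lambda$ is odd, and $p\nmid n/q$. We compute the middle exponent of $A(X)$ over two rings.

First, let $R_1$ be the localization of $\mathbb{F}_p[X]$ at $(X-1)$, with uniformizer $t=X-1$ and automorphism $X\mapsto X^{-1}$. In $R_1$ we have $n=0$, $X^q-1=t^q$ and $S_q(X)=t^{q-1}$. So (\ref{eqgram}) becomes
\[
AA^*=t^{q-1}U,\qquad U\equiv\frac nq(J-I)\pmod t.
\]
Since $\det(J-I)=(-1)^{n-1}(n-1)$ is prime to $p$, the matrix $U$ is invertible over $R_1$. By \textit{Lemma \ref{lemmiddle}}, the middle exponent over $R_1$ is $(q-1)/2$.

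Second, let $R_2$ be the localization of $\mathbb{Z}[\omega_q]$ at $(\omega_q-1)$, with complex conjugation as its automorphism. By (\ref{eqorth}), the matrix $A(\omega_q)$ satisfies $AA^*=nI$. By F1, the valuation of $n$ is $e\varphi(q)$. Hence the middle exponent over $R_2$ is $e\varphi(q)/2$.

Also by F1,
\[
R_2/(\omega_q-1)^{\varphi(q)}=R_2/pR_2\cong\mathbb{F}_p[X]/(X-1)^{\varphi(q)}\cong R_1/t^{\varphi(q)}R_1.
\]
This isomorphism sends $\omega_q$ to $X$, so it identifies the images of the two matrices. Therefore
\begin{equation}\label{eqmin}
\min\left\{\frac{q-1}2,\ \varphi(q)\right\}=\min\left\{\frac{e\varphi(q)}2,\ \varphi(q)\right\}.
\end{equation}
Since $\varphi(q)\ge q/2$, the left side is less than $\varphi(q)$. If $e\ge2$, the right side equals $\varphi(q)$. Hence $e=1$.
\end{IEEEproof}

\begin{example}
For a $\mathrm{GH}(\mathbb{Z}_{25},1)$, the thirteenth exponent would be $12$ over $R_1$ and $20$ over $R_2$. These numbers would have to agree after truncation at $\varphi(25)=20$. Thus no $24\times25$ CFR exists. For prime $N$ both middle exponents equal $(N-1)/2$, and there is no conflict.
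\end{example}

\section{Nonexistence at Squarefree Orders}
In this section, $m>1$ is odd and squarefree, $\lambda$ is odd and coprime to $m$, and $A(X)$ comes from a $\mathrm{GH}(\mathbb{Z}_m,\lambda)$ of order $n=m\lambda$. Put $K=\mathbb{Q}(\omega_m)$. For each divisor $d>1$ of $m$, define
\[
\xi_d=\prod_{p\mid d}\omega_p,\qquad \Delta_d=\det A(\xi_d)\in\mathbb{Z}[\xi_d],
\]
where the product is over primes. Then $\xi_d$ is a primitive $d$-th root of unity, and (\ref{eqorth}) gives
\begin{equation}\label{eqnorm}
\Delta_d\bar\Delta_d=n^n.
\end{equation}

We shall compare $\Delta_d$ with $\Delta_{dp}$. They are obviously congruent modulo each prime above $p$, but both may be highly divisible by that prime. The next two lemmas give the stronger statement that their \emph{ratio} is congruent to $1$.

\begin{lemma}\label{lemlocal}
Let $R$ be a commutative local ring with maximal ideal $\mathfrak m$, and let $c\in\mathfrak m\setminus\mathfrak m^2$. If square matrices $A,B$ over $R$ satisfy $AB=cI$, then $\det A=c^su$ for an integer $s\ge0$ and a unit $u$ of $R$.
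\end{lemma}

\begin{IEEEproof}
By pivoting on unit entries as long as possible, we find invertible matrices $V,W$ with
\[
VAW=\begin{bmatrix}I&0\\0&A'\end{bmatrix},
\]
where $A'$ is an $s\times s$ matrix with all entries in $\mathfrak m$. If $s=0$, we are done. Otherwise let $B'$ be the lower right $s\times s$ block of $W^{-1}BV^{-1}$. Then $A'B'=cI$.

Suppose that $B'$ is singular modulo $\mathfrak m$. Then there is a vector $x\in R^s$, with at least one unit coordinate, such that all coordinates of $B'x$ lie in $\mathfrak m$. All coordinates of $cx=A'(B'x)$ then lie in $\mathfrak m^2$. This gives $c\in\mathfrak m^2$, a contradiction. Hence $\det B'$ is a unit, and the lemma follows from $\det A'\det B'=c^s$.
\end{IEEEproof}

\begin{lemma}\label{lemratio}
Let $p$ be a prime factor of $m$, and let $d>1$ divide $m/p$. For every prime $\mathfrak P$ of $K$ above $p$, the ratio $\Delta_d/\Delta_{dp}$ is a $\mathfrak P$-unit and
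\[
\Delta_d/\Delta_{dp}\equiv1\pmod{\mathfrak P}.
\]
\end{lemma}

\begin{IEEEproof}
Let $\mathcal O$ be the localization of $\mathbb{Z}[\xi_d]$ at the prime below $\mathfrak P$. By F2, it is a discrete valuation ring with uniformizer $p$. Put
\[
R=\mathcal O[Y]/(Y^p-1).
\]
This ring is finite over $\mathcal O$, and $R/pR=(\mathcal O/p\mathcal O)[Y]/(Y-1)^p$ is local. Hence $R$ is local, with maximal ideal $\mathfrak m=(p,Y-1)$. The substitution $Y\mapsto1$ maps $\mathfrak m^2$ into $p^2\mathcal O$. Since $p$ divides $n$ exactly once, we have $n\in\mathfrak m\setminus\mathfrak m^2$.

The element $z=\xi_dY$ satisfies $z^m=1$. Moreover, $z-1\equiv\xi_d-1\not\equiv0\pmod{\mathfrak m}$ by F2, because $d>1$. So $z-1$ is a unit, and (\ref{eqorth}) holds over $R$. By \textit{Lemma \ref{lemlocal}},
\[
\det A(\xi_dY)=n^su(Y)
\]
for an integer $s\ge0$ and a unit $u(Y)$ of $R$.

The substitutions $Y\mapsto1$ and $Y\mapsto\omega_p$ are homomorphisms from $R$ to the local ring of $K$ at $\mathfrak P$. They give
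\[
\Delta_d=n^su(1),\qquad\Delta_{dp}=n^su(\omega_p).
\]
Both $u(1)$ and $u(\omega_p)$ are $\mathfrak P$-units. They are congruent because $\omega_p\equiv1\pmod{\mathfrak P}$, which proves the lemma.
\end{IEEEproof}

\begin{theorem}\label{thsquarefree}
Let $m>1$ be odd and squarefree, and let $\lambda$ be odd and coprime to $m$. Assume that every prime factor of $\lambda$ is self-conjugate modulo $m$, which holds in particular for $\lambda=1$. If a $\mathrm{GH}(\mathbb{Z}_m,\lambda)$ exists, then $m$ is prime.
\end{theorem}

\begin{IEEEproof}
We proceed in four steps.

\emph{Step 1: The alternating product.} Let $\mathfrak L$ be a prime of $K$ dividing $\lambda$. By F2, it is unramified and fixed by complex conjugation. Hence (\ref{eqnorm}) gives
\[
2v_{\mathfrak L}(\Delta_m)=n\,v_{\mathfrak L}(\lambda).
\]
Since $n$ is odd, it follows that $\lambda=\kappa^2$ for a positive integer $\kappa$. For $d\mid m$ put $\gamma_d=\prod_{p\mid d}\gamma_p$. We now \emph{define}
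\[
\Delta_1=(\kappa\gamma_m)^n .
\]
By F4, equation (\ref{eqnorm}) also holds for $d=1$. Set
\begin{equation}\label{eqbeta}
\beta=\prod_{d\mid m}\Delta_d^{\mu(d)}\in K.
\end{equation}
Since $\sum_{d\mid m}\mu(d)=0$, we have $\beta\bar\beta=1$.

\emph{Step 2: The residues of $\beta$.} Fix a prime factor $p$ of $m$, and put
\[
\alpha_p=\frac{\Delta_p}{(\kappa\gamma_p)^n}\in\mathbb{Q}(\omega_p).
\]
Then $\alpha_p\bar\alpha_p=(m/p)^n$ is prime to $p$. By F1, the field $\mathbb{Q}(\omega_p)$ has only one prime above $p$, and its residue field is $\mathbb{F}_p$. So $\alpha_p$ is a unit at that prime, and is congruent there to a rational integer $b_p$ with $p\nmid b_p$. Consequently $\alpha_p\equiv b_p\pmod{\mathfrak P}$ for \emph{every} prime $\mathfrak P$ of $K$ above $p$.

Pairing $d$ with $dp$ in (\ref{eqbeta}) gives
\[
\beta=\frac{\gamma_{m/p}^{\,n}}{\alpha_p}\prod_{d\mid(m/p),\ d>1}\left(\frac{\Delta_d}{\Delta_{dp}}\right)^{\mu(d)}.
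\]
By F4, $\gamma_{m/p}$ is a $\mathfrak P$-unit. By \textit{Lemma \ref{lemratio}}, it follows that $\beta$ is a $\mathfrak P$-unit and
\begin{equation}\label{eqres}
b_p\,\beta\equiv\gamma_{m/p}^{\,n}\pmod{\mathfrak P}\qquad\text{for every }\mathfrak P\text{ above }p.
\end{equation}

\emph{Step 3: $\beta$ is a root of unity.} By Step 2, $\beta$ is a unit at every prime dividing $m$. At a prime dividing $\lambda$, all the $\Delta_d$ have the same valuation, by (\ref{eqnorm}) and self-conjugacy. So $\beta$ is a unit there too. At every other prime, each $\Delta_d$ is a unit, because it is an algebraic integer dividing $n^n$. Hence $\beta\in\mathbb{Z}[\omega_m]$. Since $\beta\bar\beta=1$, F3 gives
\[
\beta^m=\varepsilon\in\{1,-1\}.
\]

\emph{Step 4: The contradiction.} Suppose that $m$ has two distinct prime factors $p$ and $p'$. Put $b=\varepsilon b_p^m$, a rational integer prime to $p$. Raising (\ref{eqres}) to the $m$-th power shows that
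\[
\gamma_{m/p}^{\,nm}-b
\]
lies in every prime of $K$ above $p$.

By F4, there is an automorphism $\sigma$ of $K$ that negates $\gamma_{p'}$ and fixes $\omega_{m/p'}$. It negates $\gamma_{m/p}$, and it permutes the primes above $p$. Since $nm$ is odd, the element
\[
\sigma\left(\gamma_{m/p}^{\,nm}-b\right)=-\gamma_{m/p}^{\,nm}-b
\]
also lies in every prime above $p$. Adding the two elements gives $p\mid2b$, which is impossible. Hence $m$ is prime.
\end{IEEEproof}

\begin{example}
Let $m=39$ and $\lambda=1$. We have
\[
|4+\omega_3|^2=13,\qquad|1+\omega_{13}+\omega_{13}^3+\omega_{13}^9|^2=3.
\]
Together with F4, this shows that each norm equation (\ref{eqnorm}) is solvable on its own. However, $\beta=\Delta_1\Delta_{39}/(\Delta_3\Delta_{13})$ must be a root of unity. This forces an odd power of $\gamma_{13}=\sqrt{13}$ to have the same residue at both primes of $\mathbb{Q}(\sqrt{13})$ above $3$. Its residues there are $1$ and $-1$, so no $38\times39$ CFR exists.
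\end{example}

\section{Strengthened Upper Bounds on CFRs}

\subsection{Complete CFRs}

\begin{theorem}\label{thmain}
For every $N\ge2$, we have $\tilde F(N)=N-1$ if and only if $N$ is prime.
\end{theorem}

\begin{IEEEproof}
For prime $N$, take $g_i(x)=ix$, $1\le i\le N-1$, in \textit{Lemma \ref{lemequiv}}. Conversely, suppose that $\tilde F(N)=N-1$. If $N$ is even, \textit{Lemma \ref{lemequiv}} gives $N=2$. If $N$ is odd, it gives a $\mathrm{GH}(\mathbb{Z}_N,1)$. Then $N$ is squarefree by \textit{Theorem \ref{thsquare}}, and hence prime by \textit{Theorem \ref{thsquarefree}}.
\end{IEEEproof}

An \emph{orthomorphism} of $\mathbb{Z}_N$ is a permutation $g$ for which $g(x)-x$ is also a permutation. Two orthomorphisms are \emph{orthogonal} if their difference is a permutation. An \emph{elation} of a projective plane is a collineation that fixes every point of a line (the axis) and every line through one point of that line (the center).

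\begin{corollary}\label{corplane}
For $N\ge2$, each of the following exists if and only if $N$ is prime:
\begin{enumerate}
\item a $\mathrm{GH}(\mathbb{Z}_N,1)$;
\item a set of $N-2$ pairwise orthogonal orthomorphisms of $\mathbb{Z}_N$;
\item a projective plane of order $N$ with an elation of order $N$.
\end{enumerate}
\end{corollary}

\begin{IEEEproof}
Part 1) follows from \textit{Theorem \ref{thmain}} and \textit{Lemma \ref{lemequiv}}. For prime $N$, the maps $x\mapsto ix$ with $2\le i<N$ give 2), and $\mathrm{PG}(2,N)$ gives 3). Conversely, adjoining the zero map and the identity to a set as in 2) gives a $\mathrm{GH}(\mathbb{Z}_N,1)$.

Now let $\rho$ be an elation of order $N$, and delete its axis to obtain an affine plane. The group $\langle\rho\rangle$ fixes every parallel class, and it acts regularly on each of the $N$ affine lines through the center. We can therefore label the points by $\mathbb{Z}_N^2$ so that these lines are $x=c$ and $\rho(x,y)=(x,y+1)$. Each of the other $N$ parallel classes then consists of the lines $y=h(x)+c$, $c\in\mathbb{Z}_N$, for some function $h$. Lines from different classes meet exactly once, so these $N$ functions are the rows of a $\mathrm{GH}(\mathbb{Z}_N,1)$.
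\end{IEEEproof}

\subsection{Nearly Complete CFRs}
A \emph{net} of order $N$ and deficiency $\delta$ has $N^2$ points and $N+1-\delta$ parallel classes. Each class partitions the points into $N$ lines of size $N$, and lines from different classes meet exactly once.

\begin{lemma}[Bruck \cite{bruck}, Metsch \cite{metsch}]\label{lemnet}
A net of order $N$ and deficiency $\delta\ge1$ extends to an affine plane of order $N$ if either of the following holds:
\begin{enumerate}
\item $N>f(\delta-1)$, where $f(x)=\frac12x^4+x^3+x^2+\frac32x$;
\item $3N>8\delta^3-18\delta^2+8\delta+4$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{thgap}
If $N$ is composite, then
\[
\tilde F(N)<N-1-\tfrac12(3N)^{1/3}.
\]
If in addition $N\ge24$, then $\tilde F(N)\le N-5$.
\end{theorem}

\begin{IEEEproof}
Put $\delta=N-1-\tilde F(N)$, so that $\delta\ge1$ by \textit{Theorem \ref{thmain}}. By \textit{Lemma \ref{lemequiv}}, there is a difference matrix of index $1$ with $N-\delta$ rows $h_i$. The lines $x=c$ and $y=h_i(x)+c$ form a net of deficiency $\delta$ on $\mathbb{Z}_N^2$.

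Suppose that one of the two claims fails. Then either $3N\ge8\delta^3$, or $N\ge24$ and $\delta\le3$. In the first case, condition 2) of \textit{Lemma \ref{lemnet}} holds. In the second, condition 1) holds, since $f(2)=23$. In both cases the net extends to an affine plane $\Pi$, and $N>(\delta-1)^2$. Call the $\delta$ added directions \emph{new}.

A \emph{transversal} is a set of $N$ points, no two of which lie on a line of the net. Every line in a new direction is a transversal. Following \cite{bruck}, we check that every transversal $T$ is a line of $\Pi$. Suppose not, and let $\ell$ be a line through two points of $T$. Join a point of $T\setminus\ell$ to the points of $T\cap\ell$. The joining lines and $\ell$ have pairwise distinct new directions, so $|T\cap\ell|\le\delta-1$. Counting along the $\delta$ new lines through one point of $T$ gives
\[
N\le1+\delta(\delta-2)=(\delta-1)^2,
\]
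a contradiction.

A new line meets each line $x=c$ once, so it is a graph $y=h(x)$. The translations $(x,y)\mapsto(x,y+c)$ preserve the net. Hence the $N$ disjoint graphs $y=h(x)+c$ are transversals, and so they form a parallel class of $\Pi$. Thus all $N$ non-vertical classes of $\Pi$ have this form, and their functions give a $\mathrm{GH}(\mathbb{Z}_N,1)$. This contradicts \textit{Corollary \ref{corplane}}.
\end{IEEEproof}

\begin{remark}
Table \ref{tab} gives the new bounds for those orders in \cite[Table I]{ye} at which a complete CFR was still listed as possible.
\end{remark}

\begin{table}[h]
\centering
\caption{Upper bounds on $\tilde F(N)$.}\label{tab}
\begin{tabular}{|l|c|c|c|c|c|c|}
\hline
$N$ & 25 & 27 & 39 & 49 & 55 & 63\\ \hline
Bound listed in \cite{ye} & 24 & 26 & 38 & 48 & 54 & 62\\ \hline
\textit{Theorem \ref{thgap}} & 20 & 22 & 34 & 44 & 50 & 58\\ \hline
\end{tabular}
\end{table}

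\section{Largest Optimal SCS Sets Based on Interleaving}
For a sequence $U=[u_0,\dots,u_{L-1}]$, write $\hat u_k=L^{-1/2}\sum_tu_t\omega_L^{-kt}$. The periodic cross-correlation of $U$ and $U'$ is
\[
\theta_{U,U'}(\tau)=\sum_{t=0}^{L-1}u_t\overline{u'_{t+\tau}}=\sum_{k=0}^{L-1}\hat u_k\overline{\hat u'_k}\,\omega_L^{-k\tau},
\]
with indices taken modulo $L$. We now free the interleaved sequences of \cite[Constructions 2--4]{ye} from any reference to CFRs, and allow arbitrary phases.

\begin{construction}\label{cons}
Fix $P\ge N\ge2$ and integers $0\le l_0<\cdots<l_{N-1}<P$, and put $L=NP$. Given any function $g:\mathbb{Z}_N\to\mathbb{Z}_N$ and any complex numbers $\epsilon_0,\dots,\epsilon_{N-1}$ of modulus $1$, define $U$ by
\[
\hat u_{Pr+l_s}=\sqrt{P/N}\;\epsilon_s\,\omega_N^{rg(s)},\qquad0\le r,s<N,
\]
and $\hat u_k=0$ on the set $\Omega$ of all remaining carriers.
\end{construction}

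Here $L-|\Omega|=N^2$, so the cross-correlation bound of \cite{ye} equals $P$. We call a set of such sequences \emph{optimal} if its members are unimodular and any two of them satisfy $|\theta_{U,U'}(\tau)|\le P$ for all $\tau$.

\begin{theorem}\label{thscs}
For every choice of $P$ and $l_0,\dots,l_{N-1}$, the largest optimal set from \textit{Construction \ref{cons}} has exactly $\tilde F(N)$ members. This number is $N-1$ if $N$ is prime, and it is less than $N-1-\frac12(3N)^{1/3}$ otherwise.
\end{theorem}

\begin{IEEEproof}
Let $U$ and $U'$ come from $(g,\epsilon)$ and $(g',\epsilon')$. Summing over $r$ gives
\[
u_t=\sum_{s:\ g(s)\equiv-t}\epsilon_s\omega_L^{l_st},\qquad
\theta_{U,U'}(\tau)=P\sum_{s:\ g(s)-g'(s)\equiv\tau}\epsilon_s\overline{\epsilon'_s}\,\omega_L^{-l_s\tau},
\]
where the congruences are modulo $N$. If $g$ is a permutation, the first sum always has one term. Otherwise it is empty for some $t$. So $U$ is unimodular if and only if $g$ is a permutation.

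Similarly, if $g-g'$ is a permutation, then $|\theta_{U,U'}(\tau)|=P$ for all $\tau$. Otherwise $\theta_{U,U'}$ vanishes at some shift. By Parseval's identity,
\[
\sum_{\tau=0}^{L-1}|\theta_{U,U'}(\tau)|^2=L\sum_{k=0}^{L-1}|\hat u_k|^2|\hat u'_k|^2=LP^2,
\]
so the magnitude then exceeds $P$ at another shift.

Thus a set is optimal exactly when its functions $g$ satisfy condition 2) of \textit{Lemma \ref{lemequiv}}. The remaining claims are \textit{Theorems \ref{thmain}} and \textit{\ref{thgap}}.
\end{IEEEproof}

\begin{remark}
Choosing one sequence from each set shows that $\tilde F(N)$ also bounds the number of zero correlation zone sets of this form whose inter-set cross-correlation is optimal at all shifts. The case $P=N$ has no forbidden carriers and covers the generalized Frank sequences of period $N^2$.
\end{remark}

\section{Conclusions}
We have proved that complete CFRs exist exactly for prime orders (see \textit{Theorem \ref{thmain}} in Section V). This determines the cyclic groups that admit a generalized Hadamard matrix of index one, and it proves the prime power conjecture for planes of order $N$ with an elation of order $N$ (see \textit{Corollary \ref{corplane}}). For composite orders, we have obtained a growing gap below $N-1$ and shown that it applies to optimal interleaved SCS sets (see \textit{Theorems \ref{thgap}} and \textit{\ref{thscs}}).

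Our bounds do not determine $\tilde F(N)$ for odd composite $N$, and we have not classified the complete CFRs of prime order. The corresponding problem for noncyclic groups also remains open. \textit{Lemma \ref{lemratio}} uses the fact that $p$ divides the order exactly once, so a noncyclic Sylow subgroup would require a different local argument.

\begin{thebibliography}{99}
\bibitem{liu} Z. Liu, Y. L. Guan, U. Parampalli, and S. Hu, ``Spectrally-constrained sequences: Bounds and constructions,'' \emph{IEEE Trans. Inf. Theory}, vol. 64, no. 4, pp. 2571--2582, 2018.
\bibitem{ye} Z. Ye, Z. Zhou, Z. Liu, X. Tang, and P. Fan, ``New spectrally constrained sequence sets with optimal periodic cross-correlation,'' arXiv:2209.12755, 2022.
\bibitem{songsong} M. K. Song and H.-Y. Song, ``New framework for sequences with perfect autocorrelation and optimal crosscorrelation,'' \emph{IEEE Trans. Inf. Theory}, vol. 67, no. 11, pp. 7490--7500, 2021.
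\bibitem{zhang} D. Zhang and T. Helleseth, ``Sequences with good correlations based on circular Florentine arrays,'' \emph{IEEE Trans. Inf. Theory}, vol. 68, no. 5, pp. 3381--3388, 2022.
\bibitem{gt} S. W. Golomb and H. Taylor, ``Tuscan squares---a new family of combinatorial designs,'' \emph{Ars Combin.}, vol. 20-B, pp. 115--132, 1985.
\bibitem{get} S. W. Golomb, T. Etzion, and H. Taylor, ``Polygonal path constructions for Tuscan-$k$ squares,'' \emph{Ars Combin.}, vol. 30, pp. 97--140, 1990.
\bibitem{song} H.-Y. Song, ``The existence of circular Florentine arrays,'' \emph{Comput. Math. Appl.}, vol. 39, no. 11, pp. 31--35, 2000.
\bibitem{evans} A. B. Evans, \emph{Orthogonal Latin Squares Based on Groups}. Springer, 2018.
\bibitem{efo} R. Egan, D. Flannery, and P. \'O Cath\'ain, ``Classifying cocyclic Butson Hadamard matrices,'' arXiv:1502.02717, 2015.
\bibitem{br} R. H. Bruck and H. J. Ryser, ``The nonexistence of certain finite projective planes,'' \emph{Canad. J. Math.}, vol. 1, pp. 88--93, 1949.
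\bibitem{delauney} W. de Launey, ``On the non-existence of generalised Hadamard matrices,'' \emph{J. Statist. Plann. Inference}, vol. 10, pp. 385--396, 1984.
\bibitem{brock} B. W. Brock, ``Hermitian congruence and the existence and completion of generalized Hadamard matrices,'' \emph{J. Combin. Theory Ser. A}, vol. 49, pp. 233--261, 1988.
\bibitem{winterhof} A. Winterhof, ``On the non-existence of generalized Hadamard matrices,'' \emph{J. Statist. Plann. Inference}, vol. 84, pp. 337--342, 2000.
\bibitem{ma} S. L. Ma, ``Planar functions, relative difference sets, and character theory,'' \emph{J. Algebra}, vol. 185, pp. 342--356, 1996.
\bibitem{bjs} A. Blokhuis, D. Jungnickel, and B. Schmidt, ``Proof of the prime power conjecture for projective planes of order $n$ with abelian collineation groups of order $n^2$,'' \emph{Proc. Amer. Math. Soc.}, vol. 130, pp. 1473--1476, 2002.
\bibitem{lander} E. S. Lander, \emph{Symmetric Designs: An Algebraic Approach}. Cambridge Univ. Press, 1983.
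\bibitem{openai} OpenAI, ``The circulant Hadamard conjecture,'' preprint, github.com/openai/math, Sep. 2026.
\bibitem{washington} L. C. Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed. Springer, 1997.
\bibitem{bruck} R. H. Bruck, ``Finite nets. II. Uniqueness and imbedding,'' \emph{Pacific J. Math.}, vol. 13, pp. 421--457, 1963.
\bibitem{metsch} K. Metsch, ``Improvement of Bruck's completion theorem,'' \emph{Des. Codes Cryptogr.}, vol. 1, pp. 99--116, 1991.
\end{thebibliography}

\end{document}
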